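\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\numberwithin{equation}{subsection}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{ques}[equation]{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\DeclareMathOperator{\Her}{Her}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ch}{char}
\newcommand{\qf}[1]{\langle #1\rangle}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}

\begin{document}

\title[Cubic subfields and the classification of Albert algebras]{Cubic subfields and the classification of Albert algebras by their cohomological invariants}
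\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17C40; Secondary 11E72, 20G15, 20G41}

\begin{abstract}
Serre asked whether an Albert algebra, or equivalently a simple algebraic group of type $F_4$, is determined by its invariants $f_3$, $f_5$ and $g_3$. We show that the answer is yes over every field, and that $f_3$ and $g_3$ determine the algebra up to isotopy. The main step is a criterion for extending an isomorphism between cubic subfields of two Albert division algebras to the algebras themselves. As a consequence, a torsor under a group of type $F_4$ has a rational point as soon as it has a zero-cycle of degree one.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The simple algebraic groups of type $G_2$ over a field $F$ are the automorphism groups of octonion algebras. An octonion algebra is determined by its norm, so these groups are classified by $3$-fold Pfister forms.

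The groups of type $F_4$ are in the same way the automorphism groups of Albert algebras, the exceptional simple Jordan algebras of dimension $27$. An Albert algebra $J$ has three basic invariants, due to Serre and Rost and extended to all characteristics by Petersson and Racine: a $3$-fold Pfister form $f_3(J)$, a $5$-fold Pfister form $f_5(J)$, and a class $g_3(J)\in H^3(F,\Z/3(2))$. The last of these is nonzero exactly when $J$ is a division algebra. See \cite[\S40]{KMRT} or \cite[\S13]{P19}.

\subsection{Classification by invariants}
We are concerned with the following question of Serre \cite{Se}.

\begin{ques}\label{q.serre}
Are two Albert algebras with the same invariants $f_3$, $f_5$, $g_3$ isomorphic?
\end{ques}

It is the first problem on the list of Petersson and Racine \cite{PR94}. The fourth asks whether $f_3$ and $g_3$ classify Albert algebras up to isotopy, that is, up to similarity of their cubic norm forms.

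When $g_3=0$, both answers are positive by classical theorems of Albert, Jacobson and Springer. For division algebras there are several partial results. Parimala, Sridharan and Thakur \cite{PST} treated two Tits constructions built on the same algebra with involution, and Thakur \cite{Th} proved the corresponding statement for isotopy; see \cite{P04} for arbitrary characteristic. Rost showed in an unpublished note \cite{Ro} that algebras with the same invariants become isomorphic over two finite extensions of coprime degrees. The preprint \cite{CLP} of Chernousov, Lourdeaux and Pianzola announces a positive answer when $f_3$ is hyperbolic, i.e., for first Tits constructions. Question~\ref{q.serre} is recorded as open in the recent paper \cite[\S3]{PT}. We settle both problems in general, without using \cite{Ro} or \cite{CLP}.

\begin{mainthm}\label{A}
Albert algebras $J$ and $J'$ over a field $F$ are isomorphic if and only if $f_3(J)=f_3(J')$, $f_5(J)=f_5(J')$ and $g_3(J)=g_3(J')$.
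\end{mainthm}

\begin{mainthm}\label{B}
Albert algebras $J$ and $J'$ over a field $F$ are isotopic if and only if $f_3(J)=f_3(J')$ and $g_3(J)=g_3(J')$.
\end{mainthm}

The characteristic of $F$ is arbitrary in both theorems. Serre also asked whether a torsor under a connected linear group has a rational point if it has a zero-cycle of degree one. Garibaldi and Hoffmann \cite{GH} proved this for the groups of type $F_4$ with $g_3=0$, and pointed out the link between the remaining case and Question~\ref{q.serre}. We can remove the restriction on $g_3$.

\begin{cor}\label{c.zero}
Let $G$ be a simple algebraic group of type $F_4$ over a field $F$. Every $G$-torsor with a zero-cycle of degree one has an $F$-point.
\end{cor}

\subsection{Extending isomorphisms of cubic subfields}
Our starting point is the Skolem-Noether theorem of Garibaldi and Petersson \cite{GP}, which compares two embeddings of a cubic \'etale algebra $E$ into one Albert algebra. Their method is to place both copies of $E$ in a subalgebra of dimension $9$, where associative algebras are available, and to remove the remaining discrepancy by twisting with an element of $E$. We use this method to compare embeddings into two different Albert algebras.

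A cubic subfield $E\subseteq J$ gives rise to an $8$-dimensional quadratic form over $E$, its \emph{Springer form} (\ref{ss.springer}). Together with $g_3$, it determines the pair $(J,E)$.

\begin{mainthm}\label{C}
Suppose $\ch F\ne2,3$, and let $J$, $J'$ be Albert division algebras over $F$ that both contain the cubic field extension $E$. The identity of $E$ extends to an isomorphism $J\to J'$ if and only if $g_3(J)=g_3(J')$ and the Springer forms of $E\subseteq J$ and $E\subseteq J'$ are isometric.
\end{mainthm}

The subalgebra generated by $E$ and a vector orthogonal to it is described by the values of the Springer form and of the cubic norm on that vector. So Theorem~\ref{C} comes down to solving one quadratic equation over $E$ and one cubic equation over $F$ (Prop.~\ref{p.match}). The central observation of this paper is that a solution over an extension of degree $n$ prime to $3$ descends to $F$ (Th.~\ref{t.descent}). As in Springer's theorem on extensions of odd degree, and in Coray's work on cubic forms \cite{Co}, we lift a solution to a vector of polynomials. The usual lift has degree $n-1$, which is too large for a cubic equation. Here, however, a single solution produces an isomorphism of algebras, hence a whole linear space of solutions, and one of these has a lift of degree at most $n/2$.

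A solution over some extension of degree prime to $3$ is found in \S\ref{s.special} by computing a Chern number. Theorem~\ref{B} then follows by twisting with elements of $E$ (\S\ref{s.isotopy}). For Theorem~\ref{A} we apply the general position lemma of \cite{GP} inside an auxiliary reduced algebra (\S\ref{s.isom}). Characteristics $2$ and $3$ are handled by lifting to characteristic zero (\S\ref{s.lift}).

\subsection{Conventions}
\emph{In \S\S\ref{s.jordan}--\ref{s.isom} we assume $\ch F\neq 2,3$.} A subscript field denotes extension of scalars. We use one symbol for a nondegenerate quadratic form and for its class in the Witt ring $W(F)$; forms of equal dimension are isometric exactly when their classes agree. We use without comment that an isotropic Pfister form is hyperbolic and that the nonzero values of a Pfister form are its similarity factors. For these facts, for Springer's theorem and for the Arason-Pfister Hauptsatz, see \cite{EKM}.

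\section{Jordan algebras of degree $3$}\label{s.jordan}

This section collects the known results that we need. General references are \cite[Chap.~IX]{KMRT} and \cite{GPR}; our notation is close to that of \cite[\S\S2, 3]{GP}.

\subsection{Norm, adjoint and trace}
Let $A$ be an absolutely simple Jordan $F$-algebra of degree $3$. It has a cubic norm $N$, a bilinear trace $T$, and a quadratic adjoint $x\mapsto x^\sharp$ with bilinearization $x\times y$. They satisfy
\[
x^{\sharp\sharp}=N(x)x,\qquad N(x^\sharp)=N(x)^2,\qquad U_xy=T(x,y)x-x^\sharp\times y .
\]
Since $N$ and $1$ determine $T$, a linear bijection between two such algebras that preserves units and adjoints is an isomorphism. The \emph{trace form} of $A$ is $Q_A(x):=T(x,x)$.

If $N$ is anisotropic, then $A$ is a division algebra, and every element outside $F$ generates a cubic subfield. Otherwise $A$ is \emph{reduced}: it is isomorphic to the algebra $\Her_3(C,\Gamma)$ of $\Gamma$-hermitian matrices over a composition algebra $C$, for some $\Gamma=\diag(c_1,c_2,c_3)$. Writing $n_C$ for the norm of $C$, we then have
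\begin{equation}\label{e.redtrace}
Q_A=\qf{1,1,1}+\qf{2}\qf{c_2c_3,c_3c_1,c_1c_2}\,n_C .
\end{equation}
A \emph{frame} is a triple of orthogonal idempotents with trace $1$ and adjoint $0$. Each idempotent with trace $1$ and adjoint $0$ belongs to a frame, and each frame $(e_1,e_2,e_3)$ is the diagonal one for some presentation $A\cong\Her_3(C,\Gamma)$. On the Peirce space $A_{23}$ we have $x^\sharp=-s(x)e_1$ for a quadratic form $s\cong\qf{c_2c_3}n_C$, which we call the \emph{Peirce form} of the frame.

\subsection{Isotopes}\label{ss.isotopes}
For invertible $p\in A$, the isotope $A^{(p)}$ is the Jordan algebra on the same vector space with unit $p^{-1}$, norm $N(p)N$, adjoint $x\mapsto N(p)U_p^{-1}x^\sharp$ and bilinear trace $T(U_px,y)$. For invertible $r\in A$ and $c\in F^\times$,
\[
(A^{(p)})^{(r)}=A^{(U_pr)},\qquad A^{(cp)}\cong A^{(p)},\qquad A^{(r^2)}\cong A .
\]
Two algebras are \emph{isotopic} if one is isomorphic to an isotope of the other.

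\begin{thm}[{Petersson-Racine \cite{PR84}}]\label{t.PR}
Let $J$ be an Albert $F$-algebra and $E/F$ a cubic field extension. Then $J_E$ is reduced if and only if $E$ embeds in an isotope of $J$.
\end{thm}

\subsection{Subalgebras of dimension $9$}\label{ss.nine}
By a \emph{$9$-subalgebra} of an Albert algebra we mean an absolutely simple subalgebra $M$ of degree $3$ and dimension $9$. In an Albert division algebra, every subalgebra of dimension $9$ is of this kind. We can write $M=H(B,\tau)$, the symmetric elements of an associative algebra $B$ of degree $3$ with unitary involution $\tau$ \cite[37.12]{KMRT}. The centre $K$ of $B$ is a quadratic \'etale $F$-algebra, and it is the coordinate algebra of $M$ when $M$ is reduced. For invertible $p\in M$ we have $M^{(p)}\cong H(B,\Int(p^{-1})\circ\tau)$.

\begin{thm}[{Haile-Knus-Rost-Tignol; \cite[19.6]{KMRT}}]\label{t.HKRT}
Let $\tau,\tau'$ be unitary $K/F$-involutions on $B$. If $H(B,\tau)$ and $H(B,\tau')$ have isometric trace forms, then $\tau'=\Int(u)\circ\tau\circ\Int(u)^{-1}$ for some $u\in B^\times$.
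\end{thm}

\begin{lem}[{Garibaldi-Petersson \cite[Lemma~7.2.2]{GP}}]\label{l.GP}
Suppose $F$ is infinite, and let $i,i'$ be embeddings of a cubic \'etale algebra $E$ into an Albert algebra $J$. There are automorphisms $\varphi,\varphi'$ of $J$ such that $\varphi i(E)$ and $\varphi'i'(E)$ generate a $9$-subalgebra.
\end{lem}

\subsection{The invariants}\label{ss.inv}
The invariants of an Albert algebra $J$ commute with extension of scalars and have the following properties; see \cite[\S\S37, 40]{KMRT} and \cite[\S13]{P19}.
\begin{enumerate}
\item[(a)] $Q_J=\qf{1,1,1}+\qf2(f_5(J)-f_3(J))$, and $Q_J$ determines both $f_3(J)$ and $f_5(J)$. Moreover $f_3(\Her_3(C,\Gamma))=n_C$.
\item[(b)] $g_3(J)=0$ if and only if $J$ is reduced. Thus a division algebra stays one over a finite extension of degree prime to $3$.
\item[(c)] Isotopic algebras have the same $f_3$ and $g_3$.
\item[(d)] Reduced algebras with the same $f_3$ are isotopic, and those with the same $f_3$ and $f_5$ are isomorphic.
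\end{enumerate}

\begin{thm}[{Parimala-Sridharan-Thakur \cite{PST}}]\label{t.PST}
Let $J,J'$ be Albert algebras with the same $f_3$ and $g_3$. Every isomorphism from a $9$-subalgebra of $J$ onto a $9$-subalgebra of $J'$ extends to an isomorphism $J\to J'$.
\end{thm}

This statement combines two results. The algebras $J$ and $J'$ are Tits constructions on the same $(B,\tau)$, so they are isomorphic by the classification theorem of \cite{PST}; for split $K$ this is the Merkurjev-Suslin theorem on reduced norms. The isomorphism can then be adjusted by the Skolem-Noether theorem for $9$-subalgebras \cite[40.15]{KMRT}. See also \cite[\S5]{P04}.

\section{Cubic subfields and their Springer forms}\label{s.springer}

In this section $E$ is a cubic field extension of $F$, with norm $N_E$, trace $T_E$ and discriminant $\delta\in F^\times$. The letter $A$ denotes an absolutely simple Jordan algebra of degree $3$ and dimension $9$ or $27$ that contains $E$.

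\subsection{The Springer decomposition}\label{ss.springer}
Let $V$ be the orthogonal complement of $E$ for $T$, so that $A=E\oplus V$. For $a\in E$ and $v\in V$, put $a\cdot v:=-a\times v$ and write
\[
v^\sharp=-q(v)+\beta(v),\qquad q(v)\in E,\quad \beta(v)\in V .
\]
Then $V$ is an $E$-vector space and $q=q_A$ is a nondegenerate quadratic form on it \cite[\S38.A]{KMRT}. This is the \emph{Springer form} of $E\subseteq A$. For $a,b\in E$, $v\in V$ and $w:=\beta(v)$, we have
\begin{align}
(a+v)^\sharp&=\bigl(a^\sharp-q(v)\bigr)+\bigl(\beta(v)-a\cdot v\bigr),\label{e.adj}\\
N(a+b\cdot v)&=N_E(a)+N_E(b)N(v)-T_E\bigl(ab^2q(v)\bigr),\label{e.norm}\\
Q_A(a+v)&=T_E(a^2)+2T_E\bigl(q(v)\bigr),\label{e.trace}\\
q(a\cdot v+b\cdot w)&=a^2q(v)+abN(v)+b^2q(v)^\sharp,\label{e.q}\\
\beta(a\cdot v+b\cdot w)&=\bigl((aq(v))\times b+N(v)b^\sharp\bigr)\cdot v+\bigl(a^\sharp-q(v)b^\sharp\bigr)\cdot w .\label{e.beta}
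\end{align}

These identities may be checked over a separable closure, where $A=\Her_3(C,1)$, $E$ is the diagonal, and $V=C^3$ with $E$ acting componentwise. For $(ijl)$ a cyclic permutation of $(123)$ one has $q(v)_i=n_C(v_i)$ and $w_i=\overline{v_jv_l}$, and $N(v)$ is the trace of $v_1v_2v_3$. The first four identities are then immediate. The last follows from
\[
\overline{v_jw_l}=n_C(v_j)v_i,\qquad \overline{w_jv_l}=n_C(v_l)v_i,\qquad
\overline{w_jw_l}=v_i(v_jv_l)v_i=N(v)v_i-n_C(v_i)w_i .
\]

When $E/F$ is cyclic with a chosen generator $\sigma$, we write $(E,c)$ for the cyclic algebra $E\oplus Ez\oplus Ez^2$ with $za=\sigma(a)z$ and $z^3=c$.

\begin{lem}\label{l.Mv}
Let $J\supseteq E$ be an Albert division algebra and $0\ne v\in V$. Then
\[
M_v:=E\oplus E\cdot v\oplus E\cdot\beta(v)
\]
is a $9$-subalgebra. In the coordinates given by this decomposition, its adjoint depends only on $q(v)$ and $N(v)$. If $E/F$ is cyclic and $q(v)=0$, then $M_v\cong (E,N(v))^+$.
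\end{lem}

\begin{proof}
Suppose $\beta(v)=a\cdot v$ for some $a\in E$. Then $x:=a+v$ has $x^\sharp\in E$ by \eqref{e.adj}, hence $N(x)x\in E$. This is impossible because $N(x)\neq0$ and $v\ne0$. So $v$ and $\beta(v)$ are $E$-independent. Formulas \eqref{e.adj}, \eqref{e.q} and \eqref{e.beta} show that $M_v$ is stable under the adjoint and express the adjoint in terms of $q(v)$ and $N(v)$.

In $(E,c)^+$, the element $z$ is orthogonal to $E$ and has $q(z)=0$, $\beta(z)=z^2$ and $N(z)=c$. Also $a\cdot z=\sigma^2(a)z$ and $a\cdot z^2=\sigma(a)z^2$. Thus $(E,c)^+=E\oplus E\cdot z\oplus E\cdot\beta(z)$, and its adjoint is given by the same formulas. This proves the last claim.
\end{proof}

\subsection{Matching pairs}
Let $J=E\oplus V$ and $J'=E\oplus V'$ be Albert division algebras containing $E$. Primes mark the objects attached to $J'$. We call $(v,v')\in V\times V'$ a \emph{matching pair} if
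\[
(v,v')\ne(0,0),\qquad q(v)=q'(v'),\qquad N(v)=N'(v') .
\]

\begin{prop}\label{p.match}
If $J$ and $J'$ have the same $f_3$ and $g_3$ and admit a matching pair, then the identity of $E$ extends to an isomorphism $J\to J'$.
\end{prop}

\begin{proof}
Both $v$ and $v'$ are nonzero, since the norms are anisotropic. By Lemma~\ref{l.Mv}, the map $c+a\cdot v+b\cdot\beta(v)\mapsto c+a\cdot v'+b\cdot\beta'(v')$ is an isomorphism $M_v\to M_{v'}$. It extends to $J$ by Th.~\ref{t.PST}.
\end{proof}

\subsection{Twisting by elements of $E$}\label{ss.twist}
For $\lambda\in E^\times$, we regard $E$ as a subfield of $A^{(\lambda)}$ through $a\mapsto a\lambda^{-1}$. The operator $U_\lambda$ acts as $\lambda^2$ on $E$ and as $\lambda^\sharp$ on $V$. By \ref{ss.isotopes}, the complement of $E$ in $A^{(\lambda)}$ is again $V$, with the same $E$-action, and the new adjoint of $v\in V$ is $-\bigl(\lambda^\sharp q(v)\bigr)\lambda^{-1}+\lambda\cdot\beta(v)$. Therefore
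\begin{equation}\label{e.twist}
q_{A^{(\lambda)}}=\lambda^\sharp q_A .
\end{equation}

\subsection{Parameters}\label{ss.param}
We next compute the Witt class of $q_A$. The algebra $A_E$ contains $E\otimes E=Ee\times E'$. Here $e$ is the idempotent with $(a\otimes1)e=(1\otimes a)e$ for all $a\in E$, and $E'$ is a quadratic \'etale $E$-algebra with norm form $\qf{1,-\delta}$. The $e$-component of $(\lambda\otimes1)^\sharp$ is the norm of the $E'$-component of $\lambda\otimes1$, so
\begin{equation}\label{e.sharpnorm}
\qf{\lambda^\sharp}\qf{1,-\delta}=\qf{1,-\delta}\quad\text{in $W(E)$, for all $\lambda\in E^\times$.}
\end{equation}

Extend $e$ to a frame $(e,e_2,e_3)$ of $A_E$, with Peirce form $s$. On the Peirce $0$-space of $e$, the equation $x^\sharp=S(x)e$ defines a quadratic form $S$. This space has the two decompositions
\[
E'\oplus e\cdot V_E=(Ee_2\oplus Ee_3)\oplus (A_E)_{23}.
\]
The first gives $S=\qf{1,-\delta}-q_A$, because $v\mapsto e\cdot(v\otimes 1)$ identifies $V$ with $e\cdot V_E$. The second gives $S=\qf{1,-1}-s$. Hence
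\begin{equation}\label{e.peirce}
q_A=\qf{1,-\delta}+s\quad\text{in }W(E).
\end{equation}

Put $n_A:=f_3(A)$ if $A$ is an Albert algebra. If $A=H(B,\tau)$, let $n_A$ be the norm form $n_K$ of the centre of $B$. In both cases $n_A$ is unchanged by isotopy, and $s$ is similar to $(n_A)_E$.

For $\gamma\in E^\times$, let $h_\gamma$ be the ternary quadratic form $x\mapsto T_E(\gamma x^2)$ over $F$. Its determinant is $\delta N_E(\gamma)$. We say that $\gamma$ is \emph{normalized} if this is a square, and that $\gamma$ is a \emph{parameter} of $E\subseteq A$ if it is normalized and
\begin{equation}\label{e.param}
q_A=\qf{1,-\delta}+\qf{\gamma}n_A\quad\text{in }W(E).
\end{equation}

\begin{lem}\label{l.param}
\textup{(a)} If $\gamma\in E^\times$ satisfies \eqref{e.param}, then $Q_A=\qf{1,1,1}+\qf2\,h_\gamma\, n_A$ in $W(F)$.

\textup{(b)} Let $M$ be a $9$-subalgebra of an Albert algebra $J$, with $E\subseteq M$. Then $n_M$ divides $n_J$, and $E\subseteq M$ and $E\subseteq J$ have a common parameter.

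\textup{(c)} If $\gamma$ is a parameter of $E\subseteq A$, then $\lambda^\sharp\gamma$ is one of $E\subseteq A^{(\lambda)}$. Any normalized $\gamma_0$ is a parameter of $E\subseteq A^{(\gamma_0/\gamma)}$.
\end{lem}

\begin{proof}
(a) Let $\tr\colon W(E)\to W(F)$ be the transfer defined by $T_E$. We have $\tr\qf1=\qf{1,2,2\delta}$. By \eqref{e.trace} and Frobenius reciprocity,
\[
Q_A=\tr\qf1+\qf2\tr(q_A)=\qf{1,2,2\delta}+\qf{2,-2\delta}\qf{1,2,2\delta}+\qf2h_\gamma n_A .
\]
As $\qf{1,-\delta}\qf{1,\delta}=0$, the first two terms add up to $\qf{1,2,2}=\qf{1,1,1}$.

(b) Choose the frame $(e,e_2,e_3)$ in $M_E$. Its Peirce form in $M_E$ is a subform of its Peirce form in $J_E$. So $n_J$ is isotropic over $E\otimes K$, hence over $K$ by Springer's theorem, and $n_M=n_K$ divides $n_J$. (For split $K$, read $F$ in place of $K$.) If $\gamma$ is a nonzero value of the smaller Peirce form, then the two Peirce forms are $\qf\gamma n_M$ and $\qf\gamma n_J$. By \eqref{e.peirce}, equation \eqref{e.param} holds for both $M$ and $J$.

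It remains to normalize $\gamma$. Put $D:=\delta N_E(\gamma)$. By (a) and \eqref{e.redtrace}, we have $(h_\gamma-h)n_K=0$ in $W(E)$ for a ternary form $h$ of determinant $1$. Since $h_\gamma-h\equiv\qf{1,-D}$ modulo $I^2E$, the $4$-dimensional form $\qf{1,-D}n_K$ lies in $I^3E$. It is hyperbolic over $E$ by the Hauptsatz, and over $F$ by Springer's theorem. Thus $D$ is a similarity factor of $n_M$ and of $n_J$, and we may replace $\gamma$ by the normalized element $D\gamma$.

(c) The first claim follows from \eqref{e.twist}, \eqref{e.sharpnorm} and $N_E(\lambda^\sharp)=N_E(\lambda)^2$. For $\lambda=\gamma_0/\gamma$, the norm $N_E(\lambda)$ is a square. So $\lambda^\sharp=N_E(\lambda)\lambda^{-1}$ equals $\lambda$ up to a square, which gives the second claim.
\end{proof}

\begin{lem}\label{l.model}
Let $C$ be an octonion algebra and let $\gamma\in E^\times$ be normalized. There is a reduced Albert algebra $R\supseteq E$ with $f_3(R)=n_C$ for which $\gamma$ is a parameter.
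\end{lem}

\begin{proof}
Let $\Gamma$ be a diagonalization of $h_\gamma$. Then $\Her_3(F,\Gamma)$ is the algebra of self-adjoint operators on $(E,h_\gamma)$, and it contains $E$ acting by multiplication. Put $R:=\Her_3(C,\Gamma)\supseteq\Her_3(F,\Gamma)$.

Over $E$, the idempotent $e$ is the orthogonal projection onto a line on which $h_\gamma$ is $\qf\gamma$. Complete this to a diagonalization $\qf{\gamma,c_2,c_3}$ of $(h_\gamma)_E$. Since $\gamma$ is normalized, $\qf{c_2c_3}=\qf\gamma$. The three projections form a frame whose Peirce form in $\Her_3(F,\Gamma)_E$ is $\qf{c_2c_3}$. Its Peirce form in $R_E$ is similar to $(n_C)_E$ and represents $\gamma$, so it is $\qf\gamma n_C$. Now apply \eqref{e.peirce}.
\end{proof}

\section{Descent along extensions of degree prime to $3$}\label{s.descent}

\subsection{}
Let $J,J'$ be Albert division algebras containing the cubic field $E$, and suppose that
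\begin{equation}\label{e.hyp}
g_3(J)=g_3(J')\quad\text{and}\quad q\cong q' .
\end{equation}
Then $Q_J\cong Q_{J'}$ by \eqref{e.trace}, so $f_3(J)=f_3(J')$ and Prop.~\ref{p.match} applies. All of these hypotheses are preserved by finite extensions of degree prime to $3$.

\begin{thm}\label{t.descent}
Assume \eqref{e.hyp}. If there is a matching pair over a finite extension $F'/F$ of degree prime to $3$, then there is one over $F$.
\end{thm}

\begin{proof}
We use induction on $n:=[F':F]$, for all base fields at once. Let $n>1$. If $F'/F$ has a proper intermediate field, we apply the induction hypothesis twice. So we may assume $F'=F(\theta)$. Let $P\in F[t]$ be the minimal polynomial of $\theta$.

By Prop.~\ref{p.match} there is an isomorphism $J_{F'}\to J'_{F'}$ fixing $E_{F'}$ pointwise. It restricts to an $E_{F'}$-linear map $\varphi\colon V_{F'}\to V'_{F'}$ that preserves the Springer forms and the norms. Put $d:=\lfloor n/2\rfloor$ and
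\[
\Lambda:=\bigl\{(v,v')\in V[t]\times V'[t]\ \big|\ \deg v,\ \deg v'\le d,\quad \varphi(v(\theta))=v'(\theta)\bigr\}.
\]
We write $v_i,v'_i$ for the coefficients of $t^i$. The space $\Lambda$ is the kernel of an $E$-linear map from a space of dimension $16(d+1)$ to one of dimension $8n$. Thus $\dim_E\Lambda\ge8$ for $n$ odd, and $\dim_E\Lambda\ge16$ for $n$ even. For $(v,v')\in\Lambda$, both polynomials
\[
q(v)-q'(v')\in E[t]\qquad\text{and}\qquad N(v)-N'(v')\in F[t]
\]
vanish at $\theta$, so they are divisible by $P$.

We claim that some nonzero $(v,v')\in\Lambda$ satisfies $q(v)=q'(v')$. It is enough to make the degree of $q(v)-q'(v')$ less than $n$. For $n$ odd this is automatic, as $2d=n-1$. For $n$ even we need $q(v_d)=q'(v'_d)$. Consider the $E$-linear map
\[
\Lambda\longrightarrow V\times V',\qquad (v,v')\longmapsto(v_d,v'_d).
\]
If it is not injective, take a nonzero element of its kernel. Otherwise it is bijective, and we take the preimage of $(x,\psi(x))$, where $x\ne0$ and $\psi$ is an isometry from $q$ to $q'$. This proves the claim.

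Among the nonzero $(v,v')\in\Lambda$ with $q(v)=q'(v')$, choose one with $m:=\max(\deg v,\deg v')$ minimal. The coefficient of $t^{2m}$ gives $q(v_m)=q'(v'_m)$. If also $N(v_m)=N'(v'_m)$, then $(v_m,v'_m)$ is a matching pair over $F$ and we are done. Otherwise $N(v)-N'(v')$ has degree exactly $3m$, and
\[
N(v)-N'(v')=P\,r,\qquad r\in F[t],\qquad \deg r=3m-n\le n/2 .
\]
The degree of $r$ is not divisible by $3$. So $r$ has an irreducible factor $P_1$ whose degree $n_1$ is not divisible by $3$, and $n_1<n$.

Let $\theta_1$ be a root of $P_1$. The pair $(v(\theta_1),v'(\theta_1))$ satisfies both equations of a matching pair. If it were zero, then $P_1$ would divide $v$ and $v'$. As $P_1(\theta)\neq0$, the quotient $(v/P_1,v'/P_1)$ would lie in $\Lambda$, contrary to the choice of $m$. Hence there is a matching pair over $F(\theta_1)$, and the induction hypothesis applies.
\end{proof}

\section{Three-special fields: proof of Theorem \ref{C}}\label{s.special}

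A field is \emph{$3$-special} if the degree of each of its finite extensions is a power of $3$. Every field has a \emph{$3$-special closure}: an algebraic extension that is $3$-special and whose finite subextensions all have degree prime to $3$ \cite[101.16]{EKM}.

Over a $3$-special field, an Albert division algebra $J$ is isomorphic to each of its isotopes $J^{(p)}$. Indeed, the field $F[p]$ has no quadratic extension, so $p$ is a square in it.

\subsection{Existence of matching pairs}
That $g_3$ classifies Albert algebras over a $3$-special field is the result of Rost's note \cite{Ro}. We need a form of it that keeps $E$ fixed, and we give a complete proof. The use of line bundles with cubic forms and of Chern numbers modulo $3$ is borrowed from Rost's work on the chain lemma; see \cite{HW}.

\begin{prop}\label{p.special}
Let $F$ be $3$-special, and let $J,J'$ be Albert division algebras with $g_3(J)=g_3(J')$ that contain the cubic field $E$. Then there is a matching pair.
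\end{prop}

\begin{proof}
The extension $E/F$ is cyclic; fix a generator $\sigma$ of its Galois group. Put
\[
I:=\{(1,0),\ (0,1),\ (1,1),\ (1,2)\}.
\]
We assume that there is no matching pair and derive a contradiction in four steps.

\smallskip
\emph{Step 1: Let $v\in V$ and $v'\in V'$ be nonzero, with $q(v)=0=q'(v')$. Then $(E,N(v)^iN'(v')^j)$ is a division algebra for all $(i,j)\in I$.}

We must show that $N(v)^iN'(v')^j\notin N_E(E^\times)$, and we use \eqref{e.norm} throughout. If $N(v)=N_E(a)$, then $N(-a+v)=0$, which is impossible. The case $(0,1)$ is the same. If $N(v)N'(v')^2$ is a norm, then $N(v)=N_E(a)N'(v')$ for some $a$, and $(v,a\cdot v')$ is a matching pair. Finally, $w':=\beta'(v')=v'^\sharp$ has $q'(w')=0$ and $N'(w')=N'(v')^2$. If $N(v)N'(v')$ is a norm, then $N(v)=N_E(a)N'(w')$ for some $a$, and $(v,a\cdot w')$ is a matching pair.

\smallskip
\emph{Step 2: The generic element.}
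Let $\PP(J)$ be the projective space of lines in $J$. Let $F_0$ be its function field, and let $x\in J_{F_0}$ span the generic line. Let $\Omega$ be a $3$-special closure of $F_0$. Then $E_\Omega$ is a field and $J_\Omega$, $J'_\Omega$ are division algebras.

The cubic field $L:=\Omega[x]$ reduces $J_\Omega$. It therefore reduces $J'_\Omega$, which has the same $g_3$. By Th.~\ref{t.PR} it embeds in an isotope of $J'_\Omega$, hence in $J'_\Omega$ itself.

Decomposing $x$ along $E_\Omega\oplus V_\Omega$, we see that $L\subseteq M_v$ for some nonzero $v\in V_\Omega$. The field $E_\Omega$ has no quadratic extension, so $q$ has a nontrivial zero $u$ in the plane spanned by $v$ and $\beta(v)$. By Lemma~\ref{l.Mv},
\[
L\subseteq M_v=M_u\cong(E_\Omega,N(u))^+ .
\]
Thus $L$ splits $(E_\Omega,N(u))$. The same argument in $J'_\Omega$ gives a nonzero $u'\in V'_\Omega$ with $q'(u')=0$ such that $L$ splits $(E_\Omega,N'(u'))$.

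It follows that $L$ splits each algebra $(E_\Omega,N(u)^iN'(u')^j)$, and so embeds in it. The image $y_{ij}$ of $x$ satisfies
\begin{equation}\label{e.yij}
\Nrd(y_{ij})=N_{L/\Omega}(x)=N(x)\neq0\qquad ((i,j)\in I).
\end{equation}
The elements $u,u',y_{ij}$ are defined over a finite extension $F_1$ of $F_0$ of degree prime to $3$.

\smallskip
\emph{Step 3: A projective model.}
Regard $V$ and $V'$ as $F$-vector spaces. Choose a normal integral projective $F$-scheme $X$ with function field $F_1$ on which $x$, $u$, $u'$ define morphisms to $\PP(J)$, $\PP(V)$, $\PP(V')$. One obtains such an $X$ by normalizing $\PP(J)$ in $F_1$ and then normalizing the closure of a graph. Let $\cL,\cM,\cM'$ be the pullbacks of the three tautological line bundles. The norms restrict to cubic forms on these bundles, that is, to linear forms on their third tensor powers.

For $(i,j)\in I$, the line bundle $\cN_{ij}:=\cM^{\otimes i}\otimes\cM'^{\otimes j}$ carries the product cubic form. Define a vector bundle of rank $9$ by
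\[
\cA_{ij}:=E\otimes_F\bigl(\cO_X\oplus\cN_{ij}\oplus\cN_{ij}^{\otimes2}\bigr).
\]
If $z$ is a local generator of $\cN_{ij}$ on which the cubic form takes the value $c$, put
\[
\nu_{ij}(a_0+a_1z+a_2z^2):=N_E(a_0)+cN_E(a_1)+c^2N_E(a_2)-c\,T_E\bigl(a_0\sigma(a_1)\sigma^2(a_2)\bigr).
\]
This does not depend on $z$, so it defines a cubic form $\nu_{ij}$ on $\cA_{ij}$. Where $c\ne0$ it is the reduced norm of $(E,c)$. At an $F$-point of $X$, the fibres of $\cM$ and $\cM'$ are spanned by nontrivial zeros of $q$ and $q'$. By Step~1, $\nu_{ij}$ is anisotropic on the fibre at every $F$-point.

Using the generator $u^{\otimes i}\otimes u'^{\otimes j}$, we view $y_{ij}$ as a nonzero vector in the generic fibre of $\cA_{ij}$. It defines a rational section of the projective bundle $\PP(\cA_{ij})$. Replace $X$ by the normalized closure of the graph of these four sections, and pull back all bundles and forms. The properties above persist, and now $y_{ij}$ spans the generic fibre of a line subbundle $\cL_{ij}\subseteq\cA_{ij}$.

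Let $U\subseteq X$ be the open set where the five cubic forms $N|_{\cL}$ and $\nu_{ij}|_{\cL_{ij}}$ are all nonzero. It contains the generic point by \eqref{e.yij}, and it contains every $F$-point by anisotropy. The rational map $\cL\dashrightarrow\cL_{ij}$ sending $x$ to $y_{ij}$ respects the cubic forms, again by \eqref{e.yij}. So its third tensor power is an isomorphism over $U$. Since $X$ is normal, the map itself is an isomorphism over $U$. We conclude that $\cA_{ij}\otimes\cL^{-1}$ has a nowhere vanishing section on $U$.

\smallskip
\emph{Step 4: A Chern number.}
By Step~3, the class $c_9(\cA_{ij}\otimes\cL^{-1})\cap[X]$ restricts to zero on $U$, so it comes from $X\setminus U$ \cite[Prop.~1.8]{Fu}. This closed set has no $F$-point. As $F$ is $3$-special, every zero-cycle on it has degree divisible by $3$.

Put $\xi:=c_1(\cL^{-1})$, $\eta:=c_1(\cM)$, $\eta':=c_1(\cM')$ and $\eta_{ij}:=i\eta+j\eta'$. Modulo $3$,
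\[
c_9(\cA_{ij}\otimes\cL^{-1})=\xi^3(\xi+\eta_{ij})^3(\xi+2\eta_{ij})^3\equiv\xi^9-\eta_{ij}^6\,\xi^3 .
\]
Since $\dim X=26$, multiplying by $\xi^{17}$ gives
\begin{equation}\label{e.chern}
\deg\bigl(\xi^{26}\cap[X]\bigr)\equiv\deg\bigl(\eta_{ij}^6\,\xi^{20}\cap[X]\bigr)\pmod3\qquad((i,j)\in I).
\end{equation}
Now
\[
\sum_{(i,j)\in I}\eta_{ij}^6\equiv\Bigl(\sum_{(i,j)\in I}\eta_{ij}^2\Bigr)^3=\bigl(3\eta^2+6\eta\eta'+6\eta'^2\bigr)^3\equiv0\pmod 3 .
\]
Adding the four congruences \eqref{e.chern}, we find that $3$ divides $\deg(\xi^{26}\cap[X])$. But $\xi$ is the pullback of the hyperplane class of $\PP(J)=\PP^{26}$, so this degree is $[F_1:F_0]$, which is prime to $3$. This is the desired contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{C}}
The two conditions are clearly necessary. Assume that they hold. By Prop.~\ref{p.special} there is a matching pair over a $3$-special closure of $F$, hence over a finite extension of degree prime to $3$. By Th.~\ref{t.descent} there is one over $F$, and Prop.~\ref{p.match} gives the isomorphism.\qed

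\section{Isotopy: proof of Theorem \ref{B}}\label{s.isotopy}

\subsection{}
We prove Theorem~\ref{B} for $\ch F\neq2,3$. In view of \ref{ss.inv}, it suffices to show that two Albert division algebras $J,J'$ with $g_3(J)=g_3(J')$ and $\pi:=f_3(J)=f_3(J')$ are isotopic. We may replace either one by an isotope.

Choose a cubic subfield $E\subseteq J$. It reduces $J$, hence also $J'$. By Th.~\ref{t.PR} we may assume $E\subseteq J'$.

Pick $v\in V$ with $q(v)\ne0$, and put $\lambda:=q(v)^{-1}$. By \eqref{e.q} we have $\lambda^\sharp q(\beta(v))=1$. So by \eqref{e.twist}, after replacing $J$ by $J^{(\lambda)}$, we may assume that $q$ represents $1$. In the same way we may assume that $q'$ represents $1$.

By Lemmas~\ref{l.Mv} and \ref{l.param}(b), the two inclusions of $E$ have parameters $\gamma$ and $\gamma'$. Then the $16$-dimensional forms $q\perp-q'$ and $\qf{\gamma,-\gamma'}\pi_E$ are Witt equivalent, hence isometric. The first is isotropic and the second is similar to a Pfister form, so both are hyperbolic. Thus $q\cong q'$, and Theorem~\ref{C} gives $J\cong J'$.\qed

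\section{Isomorphism: proof of Theorem \ref{A}}\label{s.isom}

Given Theorem~\ref{B}, we have to compare an Albert division algebra with an isotope that has the same trace form. We first treat a special case and then reduce to it.

\subsection{Subalgebras that agree over a quadratic extension}

\begin{prop}\label{p.quad}
Let $M=H(B,\tau)$ be a $9$-subalgebra of an Albert division algebra $J$, and suppose that the centre $K=F(\sqrt d)$ of $B$ is a field. Let $d_0\in F^\times$ be such that $\qf{1,-d_0}$ divides $f_3(J)$, and let $0\neq p\in M$. If the trace forms of $M$ and $M^{(p)}$ become isometric over $F_1:=F(\sqrt{dd_0})$, then $J^{(p)}\cong J$.
\end{prop}

\begin{proof}
Replacing $p$ by $N(p)p$, we may assume that $N(p)$ is a square. Extend $\tau$ linearly to $B_1:=B\otimes_FF_1$. By Th.~\ref{t.HKRT}, there is $u\in B_1^\times$ with $\Int(p^{-1})\circ\tau=\Int(u\tau(u))\circ\tau$. Putting $z:=u^{-1}$, we get $p=c\,\tau(z)z$ for some $c\in F_1^\times$. Taking reduced norms shows that $c^3$, and hence $c$, is a norm from $K\otimes F_1$. So we may rescale $z$ to obtain
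\[
p=\tau(z)z .
\]
Write $z=x+\sqrt{dd_0}\,y$ with $x,y\in B$, taking $y=0$ if $F_1=F$. Then
\begin{equation}\label{e.xy}
p=\tau(x)x+dd_0\,\tau(y)y,\qquad \tau(x)y+\tau(y)x=0 .
\end{equation}

We claim that $p=\tau(b)\lambda b$ for some $b\in B^\times$ and some nonzero $\lambda\in M$ with $J^{(\lambda)}\cong J$. Note that $B$ is a division algebra, because $M$ is. If $x=0$, take $b=y$ and the scalar $\lambda=dd_0$.

If $x\ne0$, the second equation in \eqref{e.xy} says that $yx^{-1}$ is skew. So $\kappa:=\sqrt d\,yx^{-1}$ belongs to $M$, and the first equation becomes
\[
p=\tau(x)\,\lambda\,x,\qquad\lambda:=1-d_0\kappa^2 .
\]
Let $E\subseteq M$ be a cubic subfield containing $\kappa$, and let $\gamma$ be a parameter of $E\subseteq J$. The element $\lambda$ is a norm from $E[t]/(t^2-d_0)$, and hence so is $\lambda^\sharp=N_E(\lambda)\lambda^{-1}$. Therefore $\lambda^\sharp$ is a similarity factor of $f_3(J)_E$. Since $E\subseteq J^{(\lambda)}$ has parameter $\lambda^\sharp\gamma$, its Springer form is isometric to that of $E\subseteq J$. Theorem~\ref{C} gives $J^{(\lambda)}\cong J$, and the claim is proved.

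The map $m\mapsto bm\tau(b)$ is an isomorphism from $M^{(p)}$ onto $M^{(\lambda)}$. These are $9$-subalgebras of $J^{(p)}$ and $J^{(\lambda)}$, which have the same $f_3$ and $g_3$. By Th.~\ref{t.PST}, $J^{(p)}\cong J^{(\lambda)}\cong J$.
\end{proof}

\subsection{Proof of Theorem \ref{A}}
We still assume $\ch F\ne2,3$. Let $J$ and $J'$ have the same three invariants, and put $\pi:=f_3(J)$. By \ref{ss.inv} we may assume that they are division algebras; in particular $F$ is infinite. By Theorem~\ref{B} we may assume $J'=J^{(p)}$.

Choose a cubic subfield $E\subseteq J$ containing $p$, and a $9$-subalgebra $M\supseteq E$. Let $\gamma$ be a common parameter of $E\subseteq M$ and $E\subseteq J$. Then $\gamma':=p^\sharp\gamma$ is a parameter of $E\subseteq J'$. If $\pi$ is hyperbolic, the two Springer forms are isometric by \eqref{e.param}, and Theorem~\ref{C} finishes the proof. So assume that $\pi$ is anisotropic. Write $n_M=\qf{1,-d}$. As $n_M$ divides $\pi$, the element $d$ is not a square.

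By Lemma~\ref{l.model} there are reduced Albert algebras $R$ and $R'$ with $f_3=\pi$ that contain $E$ with parameters $\gamma$ and $\gamma'$. Lemma~\ref{l.param}(a) gives
\[
Q_R=Q_J=Q_{J'}=Q_{R'},
\]
so $R\cong R'$ by \ref{ss.inv}. We thus have two embeddings $i,i'\colon E\to R$ with parameters $\gamma,\gamma'$. Composing with automorphisms of $R$ does not change parameters. By Lemma~\ref{l.GP}, we may therefore assume that $i(E)$ and $i'(E)$ lie in one $9$-subalgebra $M_0\subseteq R$.

Write $n_{M_0}=\qf{1,-d_0}$, and apply Lemma~\ref{l.param}(b) to both embeddings. We find that $\qf{1,-d_0}$ divides $\pi$. We also obtain a parameter $\gamma_0$ of $i$ and a parameter $\gamma'_0$ of $i'$, each valid for $M_0$ as well as for $R$. Comparing the two parameters of each embedding into $R$ gives
\begin{equation}\label{e.samepi}
\qf{\gamma_0}\pi=\qf{\gamma}\pi,\qquad\qf{\gamma'_0}\pi=\qf{\gamma'}\pi\qquad\text{in }W(E).
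\end{equation}
Computing $Q_{M_0}$ from either embedding by Lemma~\ref{l.param}(a) gives
\begin{equation}\label{e.d0}
\qf{1,-d_0}\,(h_{\gamma_0}-h_{\gamma'_0})=0\qquad\text{in }W(F).
\end{equation}

We now return to $J$. Put $\lambda:=\gamma_0/\gamma$ and $\lambda':=\gamma'_0/\gamma$. By Lemma~\ref{l.param}(c), $\gamma_0$ is a parameter of $E$ in both $M^{(\lambda)}$ and $J^{(\lambda)}$, and $\gamma'_0$ is a parameter of $E$ in both $M^{(\lambda')}$ and $J^{(\lambda')}$. From \eqref{e.samepi} and Theorem~\ref{C} we get
\[
J^{(\lambda)}\cong J\qquad\text{and}\qquad J^{(\lambda')}\cong J' .
\]
Lemma~\ref{l.param}(a) also gives
\[
Q_{M^{(\lambda)}}-Q_{M^{(\lambda')}}=\qf2\qf{1,-d}\,(h_{\gamma_0}-h_{\gamma'_0}).
\]
Over $F(\sqrt{dd_0})$ we have $\qf{1,-d}=\qf{1,-d_0}$, so this difference vanishes there by \eqref{e.d0}. Finally, $M^{(\lambda')}\subseteq J^{(\lambda')}$ is the isotope of $M^{(\lambda)}\subseteq J^{(\lambda)}$ by the element $\lambda'\lambda^{-2}$. Prop.~\ref{p.quad}, applied to $M^{(\lambda)}\subseteq J^{(\lambda)}$, shows that $J^{(\lambda')}\cong J^{(\lambda)}$. Hence $J'\cong J$.\qed

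\section{Characteristics $2$ and $3$, and zero-cycles}\label{s.lift}

\subsection{Lifting to characteristic zero}
We complete the proofs of Theorems~\ref{A} and \ref{B} by a lifting argument of the kind used in \cite[\S8]{GP} and \cite[\S4]{CLP}. Only the ``if'' directions need proof \cite[\S13]{P19}. Albert algebras are now quadratic Jordan algebras.

In every characteristic the invariants commute with extension of scalars. For $\Her_3(C,\diag(c_1,c_2,c_3))$ one has $f_3=n_C$ and $f_5=\qf{1,c_2c_3,c_3c_1,c_1c_2}\otimes n_C$. For a first Tits construction $J(D,\mu)$ one has $g_3=[D]\cup(\mu)$. See \cite[\S13]{P19}.

Let $\ch F\in\{2,3\}$, and let $O$ be a complete discrete valuation ring with residue field $F$ and fraction field $\hat F$ of characteristic zero. For a reductive group scheme $G$ over $O$, consider
\begin{equation}\label{e.lift}
H^1(F,G)\xleftarrow{\ \sim\ }H^1(O,G)\hookrightarrow H^1(\hat F,G).
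\end{equation}
The left map is bijective by Hensel's lemma, and the right one is injective by \cite{Ni}, \cite{Gu}. We apply this to the automorphism group and to the structure group of the split Albert algebra. Both are reductive, and their torsors over a field classify Albert algebras up to isomorphism and up to isotopy, respectively \cite{GPR}.

Thus an Albert $F$-algebra $J$ has a unique lift to $O$; call its generic fibre $\hat J$. By \eqref{e.lift}, if $\hat J$ and $\hat J'$ are isomorphic, or isotopic, then so are $J$ and $J'$. Passing to a finite separable extension of $F$ corresponds to passing to the unramified extension of $\hat F$ with that residue field. Theorems~\ref{A} and \ref{B} over $F$ now follow from the same theorems over $\hat F$ and the next lemma.

\begin{lem}
If one of the invariants $f_3$, $f_5$, $g_3$ agrees on $J$ and $J'$, then it agrees on $\hat J$ and $\hat J'$.
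\end{lem}

\begin{proof}
Consider $f_3$ or $f_5$. By Springer's theorem we may pass to a separable extension of odd degree, so we may assume that $J$ and $J'$ are reduced. The algebra $\Her_3(C,\Gamma)$ is lifted by lifting $C$ and $\Gamma$. Hence the Pfister forms of $\hat J$ and $\hat J'$ come from nonsingular quadratic forms over $O$ that reduce to those of $J$ and $J'$. By Hensel's lemma, such forms are isometric if their reductions are.

Consider $g_3$. We may pass to a separable extension of degree dividing $4$, so we may assume that $J$ and $J'$ are first Tits constructions. Write $J=J(D,\mu)$. By Wedderburn's theorem $D$ is a cyclic algebra $(\chi,a)$, with $\chi\in H^1(F,\Z/3)$. Then $\hat J=J((\hat\chi,\hat a),\hat\mu)$, where $\hat\chi$ is the unramified lift of $\chi$ and $\hat a,\hat\mu\in O^\times$ lift $a,\mu$. There is a homomorphism
\[
H^3(F,\Z/3(2))\longrightarrow H^3(\hat F,\Z/3(2)),\qquad \chi\cup(a)\cup(\mu)\longmapsto\hat\chi\cup(\hat a)\cup(\hat\mu).
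\]
It is inflation if $\ch F=2$, and it is constructed in \cite{Ka} if $\ch F=3$. It sends $g_3(J)$ to $g_3(\hat J)$ and $g_3(J')$ to $g_3(\hat J')$.
\end{proof}

\subsection{Proof of Corollary \ref{c.zero}}
Write $G=\Aut(J)$. A $G$-torsor is the variety of isomorphisms from $J$ to some Albert algebra $J'$. If it has a zero-cycle of degree one, then $J$ and $J'$ become isomorphic over an extension of odd degree and over an extension of degree prime to $3$. The first shows, by Springer's theorem, that they have the same $f_3$ and $f_5$. The second shows, by restriction and corestriction, that they have the same $g_3$. So $J\cong J'$ by Theorem~\ref{A}.\qed

\end{document}
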